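\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\ve}{\varepsilon}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\DC}{\mathrm{DC}}

\title{Levi-flat tori in Calabi--Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge2$ we construct families of Calabi--Yau hypersurfaces of dimension $n$ carrying a Zariski dense entire curve whose closure is a real analytic Levi-flat $(n+1)$-torus. These families have codimension $n-1$ in moduli, which is optimal. For $n\ge3$, every hypersurface in a dense Zariski open set contains Levi-flat $n$-tori filling a set of positive volume, and on a very general hypersurface their leaves can be taken Zariski dense.
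\end{abstract}

\maketitle

\section{Introduction}

Koike and Uehara \cite{KU22} used their gluing method \cite{KU19} to construct an $18$-dimensional family of projective K3 surfaces, each carrying a Zariski dense entire curve whose Euclidean closure is a real analytic Levi-flat $3$-torus. In this paper we prove the corresponding theorem in every dimension, with the optimal number of moduli. We then show that, from dimension three on, Levi-flat tori exist over a Zariski open subset of the moduli space.

Fix $n\ge2$ and put $d=n+2$, $m=n-1$ and $\cP=H^0(\PP^{n+1},\cO(d))$. For $F\in\cP$ let $X_F=\{F=0\}$, and let $\Omega_F$ be the residue volume form on its smooth locus. The smooth $X_F$ depend on
\[
\nu_n=\binom{2n+3}{n+1}-(n+2)^2
\]
moduli. A \emph{linear $k$-torus} (Definition~\ref{def:torus}) is a real analytic Levi-flat submanifold $(\mathbb S^1)^k$ whose Levi foliation is linear, with dense leaves of complex dimension one. It is the closure of the image of a holomorphic immersion of $\C$ with bounded derivative. In an $n$-fold one has $k\le n+1$, and our first theorem treats the largest value.

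\begin{theorem}\label{thm:A}
Let $n\ge2$.
\begin{enumerate}[label=(\roman*)]
\item There is a family $(X_b)_{b\in B}$ of smooth hypersurfaces of degree $n+2$ in $\PP^{n+1}$, with injective Kodaira--Spencer map and $\dim B=\nu_n-(n-1)$, whose members contain linear $(n+1)$-tori depending continuously on $b$. In particular, each $X_b$ receives a Zariski dense holomorphic immersion of $\C$ whose Euclidean closure is a real analytic Levi-flat $(n+1)$-torus. Such tori exist for all $F$ in a subset of $\cP$ of positive Lebesgue measure.
\item Every family of such hypersurfaces with injective Kodaira--Spencer map and continuously varying linear $(n+1)$-tori has dimension at most $\nu_n-(n-1)$.
\end{enumerate}
\end{theorem}

For $n=2$ we have $\dim B=18$, and (i) recovers \cite[Theorem 1.1]{KU22} with quartic surfaces. (Almost every member is non-Kummer, since projective Kummer surfaces form countably many $3$-dimensional families.) For $n=3$ we obtain a $99$-dimensional family of quintic threefolds.

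The restriction in (ii) comes from the periods of $\Omega_F$ on the torus. It disappears when the dimension of the torus is lowered by one.

\begin{theorem}\label{thm:B}
Let $n\ge3$. There is a dense Zariski open set $\mathcal U\subset\cP$ of smooth hypersurfaces with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every $F\in\mathcal U$, the hypersurface $X_F$ contains a family of pairwise disjoint linear $n$-tori whose union has positive volume.
\item If the coefficients of $F\in\mathcal U$ are algebraically independent over $\Q$, the family can be chosen so that every leaf of every torus is Zariski dense in $X_F$.
\end{enumerate}
\end{theorem}

Thus a very general quintic threefold contains a Zariski dense entire curve whose closure is a real analytic Levi-flat $3$-torus. No Diophantine condition is imposed on $F$, and (i) applies to hypersurfaces defined over $\Q$. We do not know whether Theorem~\ref{thm:B} holds for every smooth hypersurface. For the members of $\mathcal U$ not covered by (ii), we prove only that the Zariski closure of a leaf has codimension at most one.

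Let us recall the related work. Lequen \cite{Leq}, from whom we take the word ``linear'', combined \cite{KU19} with ergodicity to find linear $3$-tori in almost every K3 surface. That argument uses the Torelli theorem and a homogeneous period domain. Campana's conjecture \cite{Cam} predicts Zariski dense entire curves on all Calabi--Yau manifolds. For K3 surfaces, Euclidean dense entire curves are obtained in the recent preprint \cite{OAI}. Theorem~\ref{thm:B}~(ii) confirms the prediction for very general Calabi--Yau hypersurfaces of dimension at least three.

For Theorem~\ref{thm:A} we start, as Koike and Uehara do, from Arnol'd's neighborhood of an elliptic curve in a nine-point blow-up of $\PP^2$. We embed a $(\C^*)^{n-2}$-bundle over the punctured neighborhood in a singular hypersurface, and then deform the hypersurface. For Theorem~\ref{thm:B} we treat a plane cubic in $X_F$ like an elliptic periodic orbit of a volume-preserving flow. We attach a twist condition to it, show that this condition is algebraic, and verify it by a degeneration.

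Both proofs rest on a KAM theorem, which we prove in the form needed. Its iteration is Arnol'd's \cite{Arn63}. It is a variant of the theorems on tori of codimension one in \cite{CS,Xia} and of Stolovitch's holomorphic KAM theorem \cite{Sto}, and the twist condition is of R\"ussmann's type \cite{Rus}. KAM methods were applied to quasi-periodic holomorphic curves by Moser \cite{Mos}. Analytic families of tori with a fixed frequency, which we use for Zariski density, appear in \cite{EFK}.

After the preliminaries in Section~\ref{sec:prelim}, we prove the KAM theorem in Section~\ref{sec:KAM} and study plane cubics in Section~\ref{sec:cubics}. Section~\ref{sec:proofs} contains the proofs of the main theorems, apart from a calculation carried out in Section~\ref{sec:calc}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Linear tori}

Put $\T^k=\R^k/\Z^k$, $\T^k_\rho=\{\theta\in\C^k/\Z^k : |\mathrm{Im}\,\theta_j|<\rho\}$ and $\mathbf e(x)=\exp(2\pi\ii x)$. We write $\partial_\omega$ for the constant vector field $\omega\in\C^k$.

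\begin{definition}\label{def:torus}
Let $\omega\in\C^k$ satisfy $\ell\cdot\omega\ne0$ for all $\ell\in\Z^k\setminus\{0\}$. A \emph{linear $k$-torus of frequency $\omega$} in a complex manifold $X$ is a holomorphic map $u\colon\T^k_\rho\to X$ such that $\ker du=\C\omega$ everywhere and $u|_{\T^k}$ is an embedding. We use the same name for $u(\T^k)$.
\end{definition}

As $du$ is injective on $\R^k$, the vectors $\omega$ and $\bar\omega$ are independent. The complex tangent spaces of $u(\T^k)$ are the lines $du(\C\bar\omega)$. They are tangent to the holomorphic immersions
\[
\C\ni z\longmapsto u(\theta+z\bar\omega+\bar z\omega)\qquad(\theta\in\T^k),
\]
each of which has dense image in $u(\T^k)$ by Kronecker's theorem. The Zariski closure of a leaf contains $u(\T^k_\rho)$, which has dimension $k-1$. Hence $k\le\dim X+1$, and the leaves are Zariski dense in case of equality.

Suppose that $u$ is a submersion with kernel $\C\omega$, and that $\beta$ is a holomorphic form of top degree on its target. Then
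\begin{equation}\label{eq:const}
u^*\beta=c\,\iota_{\partial_\omega}(d\theta_1\wedge\dots\wedge d\theta_k)\quad\text{with $c$ constant}.
\end{equation}
Indeed, closedness gives $\partial_\omega c=0$, so all nonconstant Fourier modes of $c$ vanish.

Let $C=\C/\langle1,\tau\rangle$, and let $L_1,\dots,L_m$ be flat line bundles on $C$, where $L_j$ has monodromies $\mathbf e(q_j')$ and $\mathbf e(q_j'')$. The map
\begin{equation}\label{eq:flat}
(\theta_1,\theta_2,w)\longmapsto\bigl[\theta_1+\tau\theta_2,\ \bigl(w_j\,\mathbf e(q_j'\theta_1+q_j''\theta_2)\bigr)_j\bigr]
\end{equation}
is a submersion from $\C^2/\Z^2\times\C^m$ onto $\bigoplus L_j$. Its kernel is spanned by
\[
\tau\partial_{\theta_1}-\partial_{\theta_2}+2\pi\ii\sum\mu_jw_j\partial_{w_j},\qquad\mu=q''-\tau q',
\]
and $\mu_j$ modulo $\langle1,\tau\rangle$ is the coordinate of $L_j$ in $\mathrm{Pic}^0(C)$. If $q=(q',q'')$ is real and $(\tau,-1,\mu)$ satisfies no integral relation, then fixing the $|w_j|>0$ gives a linear $(m+2)$-torus of frequency $(\tau,-1,\mu)$.

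\subsection{Diophantine frequencies}

Let $\DC(\gamma,\sigma)$ be the set of $\omega\in\C^k$ with $|\ell\cdot\omega|\ge\gamma|\ell|^{-\sigma}$ for all $\ell\in\Z^k\setminus\{0\}$. The following estimates are standard (cf.\ \cite{Rus}).

\begin{lemma}\label{lem:dioph}
\begin{enumerate}[label=(\alph*)]
\item Let $s\ge1$ and $0<4\gamma<\beta<1$. Suppose that $f\colon[\frac12,1]\to\C^k$ satisfies $\|f\|_{C^{s+1}}\le C_0$, and that $\max_{0\le j\le s}|\ell\cdot f^{(j)}|\ge\beta|\ell|$ everywhere for all $\ell\in\Z^k$. Then $\{f\notin\DC(\gamma,ks)\}$ has measure at most $C\beta^{-1}(\gamma/\beta)^{1/s}$, where $C=C(k,s,C_0)$.
\item Every neighborhood of a point of $\DC(2\gamma,\sigma)$ meets $\DC(\gamma,\sigma+k)$ in a set of positive measure.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $g=\ell\cdot f/|\ell|$. Cut the interval into $O(1/\beta)$ pieces, on each of which the real or imaginary part of one $g^{(j)}$, $j\le s$, has modulus at least $\beta/4$. Let $\kappa=\gamma|\ell|^{-ks-1}$. On such a piece, $\{|g|<\kappa\}$ is empty if $j=0$, and otherwise has measure $O((\kappa/\beta)^{1/j})$ by the usual sublevel estimate. Now sum over $\ell$.

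(b) In the ball of radius $r$ about the point, the inequality indexed by $\ell$ can fail only if $r>\gamma|\ell|^{-\sigma-1}$. It then fails on a subset of relative measure $O((\gamma|\ell|^{-\sigma-k-1}/r)^2)=O(|\ell|^{-2k})$. The sum over these $\ell$ tends to $0$ with $r$.
\end{proof}

\subsection{Extension of maps}

\begin{lemma}\label{lem:ext}
Let $Z\to\Sigma$ be a holomorphic submersion to a Stein manifold. Let $\Sigma'\subset\Sigma$ be a closed submanifold or an infinitesimal neighborhood of one. Every holomorphic section over $\Sigma'$ extends to a neighborhood of $\Sigma'$.
\end{lemma}

\begin{proof}
The image of the section has a Stein neighborhood $Z'$ by \cite{Siu}. Embed $Z'$ in $\Sigma\times\C^N$ over $\Sigma$. A splitting of the vertical normal sequence gives a retraction of a neighborhood onto $Z'$ over $\Sigma$, as in the Docquier--Grauert theorem. Extend the $\C^N$-component of the section by Cartan's Theorem B, and retract.
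\end{proof}

\section{Invariant tori of volume-preserving vector fields}\label{sec:KAM}

In this section $a,m\ge1$ are arbitrary and $k=a+m-1$. We use variables $\theta\in\C^a/\Z^a$ and $w\in\C^m$, and a finite tuple $p$ of complex parameters. Put
\[
I=w_1\cdots w_m,\qquad y=(I,p),\qquad\vol=d\theta_1\wedge\dots\wedge d\theta_a\wedge dw_1\wedge\dots\wedge dw_m.
\]
The fields $Z_i=\partial_{\theta_i}$ ($i\le a$) and $Z_{a+i}=2\pi\ii(w_i\partial_{w_i}-w_m\partial_{w_m})$ ($i<m$) generate an action of $\T^k$ preserving $y$ and $\vol$. For a $\C^k$-valued function $\omega(y)$ we write $Z_\omega=\omega\cdot(Z_1,\dots,Z_k)$.

Vector fields are holomorphic and have no $p$-component. A field $\xi$ is \emph{exact} if $\iota_\xi\vol$ is exact for each $p$. It has \emph{order $\ge j$} if its $\theta$-components are $O(|w|^j)$ and its $w$-components are $O(|w|^{j+1})$.

Let $D$ be the closed unit polydisc in $y$-space, and let $G^r$ denote the open $r$-neighborhood of a set $G$. Put $\cW_\rho=\{|\mathrm{Im}\,\theta_i|<\rho,\ |w_i|<2+\rho\}$ and $\cW_\rho(G)=\cW_\rho\cap\{y\in G\}$.

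\begin{proposition}\label{prop:KAM}
Given $a,m$, $\sigma>0$ and $s\ge1$, there is a positive integer $A$ with the following property. Let $0<\rho<1$ and $C_0>0$, and let $\gamma>0$ be small in terms of these data and the number of parameters. Let $\omega$ be holomorphic on $D^\rho$ with $|\omega|\le C_0$, and let $\xi=Z_\omega+P$ be exact on $\cW_\rho(D^\rho)$ with $|P|\le\gamma^A$. Then there are maps $\omega_*\colon D^\rho\to\C^k$ and $\Phi\colon\cW_{\rho/2}\to\cW_\rho$, the latter preserving $p$, such that
\[
\|\omega_*-\omega\|_{C^s}\le\gamma,\qquad\|\Phi-\mathrm{id}\|_{C^1}\le\gamma,
\]
and the following hold with $G=\{y\in D:\omega_*(y)\in\DC(\gamma,\sigma)\}$.
\begin{enumerate}[label=(\roman*)]
\item $d\omega_*$ is complex linear on $G$. On $\cW_{\rho/2}(G)$, the differential $d\Phi$ is complex linear and $d\Phi(Z_{\omega_*})=\xi\circ\Phi$.
\item If $P$ has order $\ge1$, then $\Phi$ is the identity on $\{w=0\}$ and on its normal bundle.
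\item If $m=1$, $P(w)=0$ and $P$ has mean zero over $\T^a$, then $\omega_*=\omega$ and $\Phi$ preserves $w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put
\[
K_j=\gamma^{-(3/2)^j},\quad\ve_j=K_j^{-A},\quad r_j=K_j^{-\sigma-3},\quad\rho_j=(1+2^{-j})\rho/2.
\]
Exponents $c$ below depend only on $a,m,\sigma,s$, and $A$ is chosen large compared with them. Constants $C$ are independent of $j$ and $\gamma$.

We construct compact sets $D=G_0\supset G_1\supset\cdots$ and exact fields $\xi_j=Z_{\omega_j}+P_j$ on $\cW_{\rho_j}(G_j^{r_j})$, with $\xi_0=\xi$, $|P_j|\le\ve_j$ and $|d\omega_j|\le C$. Suppose that stage $j$ is given. We drop the index from $K_j,\ve_j,r_j$, and put $\delta=(\rho_j-\rho_{j+1})/2\ge K^{-1/2}$.

\emph{The mean.} Expand $P_j=\sum_{\ell\in\Z^k}P^\ell$ under the torus action, so that $[Z_i,P^\ell]=2\pi\ii\ell_iP^\ell$. Each $P^\ell$ is divergence free and $|P^\ell|\le\ve$. The complexified action preserves $y$, so $|P^\ell|\le C\ve e^{-\delta|\ell|/C}$ on $\cW_{\rho_j-\delta}(G_j^r)$.

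The integral of $\iota_{\xi_j}\vol$ over an orbit with $I\ne0$ is a nonzero constant times $P^0(I)$. By exactness, $P^0(I)=0$. So on $\{I\neq0\}$ the field $P^0$ is a combination of the $Z_i$ with invariant coefficients, and these are constant on the connected fibers of $y$. Thus $P^0=Z_{\Delta_j}$. Evaluation at $w=(1,\dots,1,I)$ shows that $\Delta_j$ is holomorphic on $G_j^r$ with $|\Delta_j|\le C\ve$. Put $\omega_{j+1}=\omega_j+\Delta_j$.

\emph{The homological equation.} Let
\[
G_{j+1}=\{y\in G_j:|\ell\cdot\omega_j(y)|\ge\tfrac\gamma2|\ell|^{-\sigma}\text{ for }0<|\ell|\le K\}.
\]
For these $\ell$, the function $e_\ell=2\pi\ii\,\ell\cdot\omega_j$ satisfies $|e_\ell|\ge K^{-\sigma-1}$ on $G_{j+1}^r$. Define
\[
Y^\ell=e_\ell^{-1}P^\ell+e_\ell^{-2}P^\ell(I)\,Z_{\partial\omega_j/\partial I}.
\]
Then $[Z_{\omega_j},Y^\ell]=e_\ell Y^\ell-Y^\ell(I)Z_{\partial\omega_j/\partial I}=P^\ell$. Taking divergences gives $e_\ell\operatorname{div}Y^\ell=0$. Let $Y$ and $P^\flat$ be the sums of $Y^\ell$ and $P^\ell$ over $0<|\ell|\le K$. Both are bounded by $K^c\ve$ on $\cW_{\rho_j}(G_{j+1}^r)$.

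\emph{The new error.} By Cauchy's estimates, the flow $\phi^t$ of $Y$, $0\le t\le1$, maps $\cW_{\rho_{j+1}}(G_{j+1}^{r_{j+1}})$ into $\cW_{\rho_j-\delta}(G_{j+1}^{r/4})$, and $\|\phi^t-\mathrm{id}\|_{C^2}\le K^c\ve$. Put $\phi_j=\phi^1$. It preserves $\vol$, so $\xi_{j+1}=\phi_j^*\xi_j$ is exact. We have
\[
P_{j+1}=(\phi_j^*P_j-P_j)-\int_0^1\bigl((\phi^t)^*P^\flat-P^\flat\bigr)dt+\sum_{|\ell|>K}P^\ell,
\]
and therefore $|P_{j+1}|\le K^c\ve^2+K^c\ve e^{-\sqrt K/C}\le\ve^{3/2}=\ve_{j+1}$. The bounds $|d\Delta_j|\le C\ve_j/r_j$ on $G_j^{r_j/2}$ are summable. This completes the induction.

\emph{The limit.} Choose cut-off functions $\chi_j(y)$, equal to $1$ on $G_j^{r_j/4}$ and supported in $G_j^{r_j/2}$, with $l$-th derivatives $O(r_j^{-l})$. Put
\[
\tilde\phi_j=\mathrm{id}+\chi_{j+1}\cdot(\phi_j-\mathrm{id})\colon\cW_{\rho_{j+1}}\to\cW_{\rho_j}.
\]
Both $\|\tilde\phi_j-\mathrm{id}\|_{C^2}$ and $\|\chi_j\Delta_j\|_{C^s}$ are at most $K_j^c\ve_j\le\ve_j^{1/2}$. Hence the maps $\Phi_j=\tilde\phi_0\circ\dots\circ\tilde\phi_{j-1}$ have bounded first and second derivatives and converge in $C^1$ to a map $\Phi$. Likewise $\omega_*=\omega+\sum\chi_j\Delta_j$ converges in $C^s$. The stated bounds follow.

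On $G_j$ we have $|\omega_*-\omega_j|\le2\ve_j^{1/2}$, so $G\subset G_j$ for all $j$ by induction. Over a neighborhood of $G_j$, the map $\Phi_j$ equals $\phi_0\circ\dots\circ\phi_{j-1}$, which is holomorphic and carries $\xi_j$ to $\xi$. Passing to the limit gives (i).

In case (ii), the formulas show inductively that $P_j$ and $Y$ have order $\ge1$. In case (iii), all $P_j$ and $Y$ annihilate $w$. On each slice $\{y=\mathrm{const}\}$, the map $\phi_j$ then preserves $d\theta$ and is homotopic to the identity. So it preserves the periods of $\iota_{\xi_j}d\theta$, which are the components of the mean of $\xi_j$ up to sign. Thus all $\Delta_j$ vanish.
\end{proof}

\section{Neighborhoods of plane cubics}\label{sec:cubics}

Let $n\ge3$. We use the notation of Section~\ref{sec:KAM} with $a=2$, $m=n-1$ and $k=n$. Put $\mathbf 1=(1,\dots,1)\in\Z^m$.

Let $\cH$ be the variety of pairs $(F,E)$, where $E\subset X_F$ is a smooth plane cubic and $X_F$ is smooth along $E$. It is open in a vector bundle over the variety of smooth plane cubics, so it is smooth and irreducible. Each such $X_F$ is integral, since every component meets $E$. By adjunction, $N=N_{E/X_F}$ has trivial determinant.

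For $M\ge1$, let $\cH_M\subset\cH$ be the locus where $N=L_1\oplus\dots\oplus L_m$ with $\deg L_i=0$, and $L^\alpha=\bigotimes L_i^{\alpha_i}$ is nontrivial whenever $\alpha\in\Z^m\setminus\Z\mathbf 1$ and $\sum|\alpha_i|\le M+2$.

\begin{lemma}\label{lem:H}
The set $\cH_M$ is Zariski open and dense in $\cH$, and \'etale over $\cP$. On a dense Zariski open subset, the local moduli $(\tau,\mu_1,\dots,\mu_{m-1})$ of $(E,L_1,\dots,L_{m-1})$ define a submersion.
\end{lemma}

\begin{proof}
Semistability is open, and the Jordan--H\"older factors vary algebraically. A semistable bundle of degree zero on $E$ with distinct factors is their direct sum \cite{Ati}. So $\cH_M$ is open. It is \'etale over $\cP$ because $H^0(N)=H^1(N)=0$.

By generic smoothness, it remains to show that every $(E,L_1,\dots,L_m)$ with $\deg L_i=0$ and $\bigotimes L_i=\cO_E$ occurs in $\cH$. A general map
\[
\textstyle\bigoplus L_i\longrightarrow N_{E/\PP^{n+1}}=\cO_E(3)\oplus\cO_E(1)^m
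\]
is injective on every fiber. Indeed, the bundle of such maps is globally generated, and the noninjective matrices have codimension two. The quotient is $\cO_E(d)$. By projective normality of $E$, the quotient map is the differential of some $F\in\cP$ vanishing on $E$.
\end{proof}

\begin{definition}
A \emph{presentation} of $(F,E)$ is a holomorphic submersion $U$ from a neighborhood of $\T^2\times\{0\}$ in $\C^2/\Z^2\times\C^m$ to $X_F$, such that $U(\theta,0)=[\theta_1+\tau\theta_2]$ under some isomorphism $E\cong\C/\langle1,\tau\rangle$. It is \emph{$M$-normal, with frequency $\omega(I)$,} if $\ker dU$ is spanned by a field
\begin{equation}\label{eq:normal}
Z_{\omega(I)}+g(I)\,w_m\partial_{w_m}+(\text{order}\ge M),
\end{equation}
where $\omega$ and $g$ are polynomials and $g(0)=0$.
\end{definition}

\begin{proposition}\label{prop:normal}
Locally on $\cH_M$ there is a holomorphic family of $M$-normal presentations $U_p$ such that the field $\xi$ defined by $\iota_\xi\vol=U_p^*\Omega_F$ has the form \eqref{eq:normal} with $g=0$. Its frequency at $I=0$ is proportional to $(\tau,-1,\mu_1,\dots,\mu_{m-1})$.
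\end{proposition}

\begin{proof}
Take an affine \'etale chart $\mathcal S\to\cH_M$, with universal curve and hypersurface $\mathcal E\subset\mathcal X$. We may assume that $\mathcal E\to\mathcal S$ has a section, that $N=\bigoplus L_i$, and that $\det N$ and $T_{\mathcal E/\mathcal S}$ are trivial.

Let $\varrho\colon\mathcal E^\natural\to\mathcal E$ be the universal vector extension. It is an algebraic affine-line bundle, given analytically on each fiber by $\C^2/\Z^2\to E$, $\theta\mapsto[\theta_1+\tau\theta_2]$. In algebraic cohomology, $H^0(\mathcal E^\natural,\cO)=\cO(\mathcal S)$ and $H^1(\mathcal E^\natural,\cO)=0$ \cite{Col}. If $L$ has degree zero and is nontrivial on every fiber, then $H^0$ and $H^1$ of $\varrho^*L$ vanish, since $\varrho_*\cO$ has an increasing filtration with trivial quotients. It follows that
\[
H^1\bigl(\varrho^*(N^*\otimes T_{\mathcal E/\mathcal S})\bigr)=0,\qquad
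H^1\bigl(\varrho^*(\mathrm{Sym}^jN^*\otimes T_{\mathcal X/\mathcal S})\bigr)=0\quad(j\le M+1).
\]
Let $\mathcal N$ be the total space of $\varrho^*N$. By these vanishings, $\varrho$ extends to an algebraic $\mathcal S$-morphism from the $(M+1)$-st infinitesimal neighborhood of the zero section of $\mathcal N$ to $\mathcal X$, inducing the identity on normal bundles.

Choose algebraic relative connections on the $L_i$ whose product is the trivial connection. Locally on $\mathcal S$, their monodromies give analytic coordinates $(\theta,w)$ on $\mathcal N$ as in \eqref{eq:flat}, with $\sum q_j'=\sum q_j''=0$ and with $I$ the trivialization of $\det N$. The span $\mathfrak g$ of $Z_1,\dots,Z_n$ is an algebraic vector bundle on $\mathcal S$. Indeed, it is spanned by the fields $w_i\partial_{w_i}-w_m\partial_{w_m}$ and the horizontal lifts of the invariant fields of $\mathcal E^\natural$.

Extend the morphism above to maps $U_p$ by Lemma~\ref{lem:ext}. Up to a nonzero factor depending on $p$, the form $\vol$ is algebraic, and hence so is $\xi$ modulo $O(|w|^{M+1})$. Its horizontal and vertical Taylor coefficients are algebraic sections of bundles $\varrho^*L^\alpha$. They vanish unless $\alpha\in\Z\mathbf 1$, and in that case they are functions on $\mathcal S$. Thus $\xi$ has the shape \eqref{eq:normal} for some polynomial $g$. Finally $0=\operatorname{div}\xi=(Ig)'+O(|w|^M)$, so we may take $g=0$. The value of $\omega(0)$ is read from \eqref{eq:flat}.
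\end{proof}

\begin{lemma}\label{lem:compare}
Let $U$ be as in Proposition~\ref{prop:normal}, and let $U'$ be any $M$-normal presentation of the same pair. After a change of coordinates in $U'$ which permutes the hyperplanes $\{w_i=0\}$, multiplies $I$ by a constant and preserves the span of the $Z_i$, we have $U'=U\circ\phi$, where
\[
\phi(\theta,w)=\bigl(\theta+a(I)+O(|w|^M),\ (w_ib_i(I))_i+O(|w|^{M+1})\bigr),\quad a(0)=0,\ b_i(0)=1.
\]
\end{lemma}

\begin{proof}
After an affine change of $\theta$, we have $U=U'$ on $\{w=0\}$. The map $(U,\theta_2)$ is an open embedding near $\T^2\times\{0\}$. Put $\phi=(U,\theta_2)^{-1}\circ(U',\theta_2)$. It conjugates the kernel fields normalized by $\xi(\theta_2)=-1$, and these still have the form \eqref{eq:normal}.

Let $\lambda_i,\lambda_i'$ be the coefficients of $w_i\partial_{w_i}$ in these fields at $I=0$; both tuples sum to zero. The linear part $w\mapsto\mathsf A(\theta)w$ of $\phi$ satisfies
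\[
(\tau\partial_{\theta_1}-\partial_{\theta_2})\mathsf A_{ij}=(\lambda_i-\lambda_j')\mathsf A_{ij}.
\]
So its entries are multiples of characters and $\det\mathsf A$ is constant. As the $L_i$ are distinct, each column has just one nonzero entry. We can therefore make $\mathsf A=1$ by a permitted change.

Suppose that $\phi$ commutes with the torus action in orders less than $j$, where $1\le j<M$. Compose with the inverse of this equivariant part, and let $Y$ be the term of order $j$ of the result. Then $[Z_{\omega(0)},Y]$ is invariant. By the definition of $\cH_M$, every noninvariant Fourier monomial of order $j$ is an eigenvector of $[Z_{\omega(0)},\cdot\,]$ with nonzero eigenvalue. So $Y$ is invariant, and we conclude by induction.
\end{proof}

If $ms<M$, it follows that, modulo $I^{s+1}$, the term $g$ of $U'$ vanishes, and the two frequencies differ by a constant linear map, a unit factor and a reparametrization of $I$. Hence the following subsets of $\cH_M$ do not depend on the $M$-normal presentation $U$.
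\begin{itemize}
\item For $ms<M$, the \emph{twist locus} $\mathcal T_{s,M}$ consists of the pairs for which the coefficients of $1,I,\dots,I^s$ in $\omega(I)$ span $\C^n$.
\item For $e\ge1$, the set $\mathcal A_{e,M}$ consists of the pairs for which $\varsigma\circ U=O(|w|^M)$ on $\{w_i=0\}$, for some $i$ and some nonzero $\varsigma\in H^0(X_F,\cO(e))$.
\end{itemize}
The set $\mathcal T_{s,M}$ is Zariski open. Indeed, in the proof of Proposition~\ref{prop:normal} the coefficients of $\omega$ are, up to a common factor, algebraic sections of $\mathfrak g$. The set $\mathcal A_{e,M}$ is a closed analytic subset, being locally defined by rank conditions. The next result is proved in Section~\ref{sec:calc}.

\begin{proposition}\label{prop:twist}
\begin{enumerate}[label=(\alph*)]
\item There is an $s$ such that $\mathcal T_{s,M}\ne\emptyset$ for all $M>ms$.
\item For each $e$ we have $\mathcal A_{e,M}\ne\cH_M$ for all large $M$.
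\end{enumerate}
\end{proposition}

\section{Proofs of main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:A} (i)}

We use coordinates $(x_0:x_1:x_2:v_1:\dots:v_m)$ on $\PP^{n+1}$.

\emph{Step 1: a singular model.} Let $C=\{g=0\}\subset\PP^2$ be a smooth cubic, and let $N_1,\dots,N_m\in\mathrm{Pic}^0(C)$. Denote their moduli by $(\tau,\mu)$. Put $L_i=N_i$ for $i<m$, and $L_m=(N_1\otimes\dots\otimes N_m)^{-1}$. Choose disjoint reduced divisors
\[
D_0\in|\cO_C(3)\otimes N_m^{-1}|,\qquad D_i\in|\cO_C(1)\otimes L_i^{-1}|\quad(1\le i\le m).
\]
Their sum is cut out by a form $f(x)$ of degree $d$. Set
\[
F_{\tau,\mu}=f(x)-g(x)\,v_1\cdots v_m.
\]
Locally, all these choices can be made holomorphically in $(\tau,\mu)$.

Let $S$ be the blow-up of $\PP^2$ at the nine points of $D_0$. The strict transform of $C$, again called $C$, has normal bundle $N_m$. In a thin tubular neighborhood $W$ of $C$, the strict transform of $\{f=0\}$ is a disjoint union of smooth divisors $\tilde D_1,\dots,\tilde D_m$ with $\tilde D_i\cap C=D_i$. The bundle $\mathcal L_i=\cO_W(1)(-\tilde D_i)$ restricts to $L_i$ on $C$, and $f/g$ is a nowhere vanishing section of $\bigotimes\mathcal L_i$ over $W\setminus C$. Let
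\[
V=\{(x,l_1,\dots,l_m):x\in W\setminus C,\ l_i\in\mathcal L_{i,x},\ l_1\otimes\dots\otimes l_m=(f/g)(x)\}.
\]
This is the fiber product of $\mathcal L_1^\times,\dots,\mathcal L_{m-1}^\times$ over $W\setminus C$, where $\times$ means that the zero section is removed.

Let $v_i$ be the image of $l_i$ in $\cO(1)$. This defines a map $V\to X_{F_{\tau,\mu}}$. It is injective, because at most one $v_i$ vanishes at a time and $f/g=\prod v_i$ separates the points of each exceptional curve. Its image lies in the smooth locus: where $g\ne0$ we have $d(\prod v_i)\ne0$, and at the points of $D_0$ the functions $f,g$ are local coordinates. So $V$ is an open subset of the smooth locus.

Write $\mu=q''-\tau q'$ with $q\in\R^{2m}$. Let $Q(\gamma_1)$ be the set of $q$ with
\[
\mathrm{dist}\bigl((\ell\cdot q',\ell\cdot q''),\Z^2\bigr)\ge\gamma_1|\ell|^{-m}\qquad(\ell\in\Z^m\setminus\{0\}).
\]
Almost every $q$ lies in some $Q(\gamma_1)$ with $\gamma_1>0$. For such $q$ the bundle $N_m$ is Diophantine. By Arnol'd's theorem \cite{Arn76}, a neighborhood of $C$ is then biholomorphic to a disc bundle in $N_m$. Every line bundle on it is the pull-back of its restriction to $C$ \cite[Proposition 3.3]{KU22}. So by \eqref{eq:flat}, $V$ contains a linear $(n+1)$-torus of frequency $(\tau,-1,\mu)$.

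\emph{Step 2: periods.} Fix $Q=Q(\gamma_1)$ of positive measure, a density point $q^0\in Q$, and a corresponding model $F_0$ with torus $u$. By Lemma~\ref{lem:ext}, after decreasing $\rho$, the map $u$ extends to a holomorphic family of submersions $u_F\colon\T_\rho^{n+1}\to X_F$ for $F$ near $F_0$. Define $\xi_F$ by $\iota_{\xi_F}d\theta=u_F^*\Omega_F$, and let $\varpi(F)\in\C^{n+1}$ be its mean. Up to sign, the entries of $\varpi(F)$ are the periods of $\Omega_F$ on the coordinate $n$-tori. By \eqref{eq:const}, $\xi_{F_0}$ is constant.

The manifolds $V$ form a topologically trivial family, homotopy equivalent to $N_1^\times\times_C\dots\times_CN_m^\times$. For a dense set of nearby $(\tau,\mu)$, the map $u_{F_{\tau,\mu}}$ is therefore homotopic in $V$ to the linear torus of Step 1. By \eqref{eq:const} and continuity,
\[
[\varpi(F_{\tau,\mu})]=[\tau:-1:\mu]
\]
for all nearby $(\tau,\mu)$. Thus $F\mapsto[\varpi(F)]\in\PP^n$ is a submersion near $F_0$.

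Write $[\varpi(F)]=[\tau:-1:q''-\tau q']$ with $q$ real. Then $F\mapsto q(F)$ is a real analytic submersion whose fibers are complex submanifolds of codimension $m$. The smooth $F$ with $q(F)\in Q$ have positive measure in every neighborhood of $F_0$.

\emph{Step 3: persistence.} Fix $\gamma$ small. For $F$ close enough to $F_0$ we have $|\xi_F-\partial_{\varpi(F)}|\le\gamma^A$, and $\varpi(F)\in\DC(\gamma,m)$ whenever $q(F)\in Q$. Take a smooth such $F$ with $q(F)\in Q$.

A linear substitution near the identity multiplies all periods by the same constant. So the fiber of $q$ through $F$ contains the germ of its $\mathrm{GL}_d$-orbit. This orbit has dimension $d^2$, and its tangent space is the kernel of the Kodaira--Spencer map \cite[Chapter 6]{Voi}. A small polydisc $B$ in the fiber, complementary to the orbit, therefore has dimension $\nu_n-m$ and injective Kodaira--Spencer map.

Apply Proposition~\ref{prop:KAM} (i), (iii) with $a=n+1$, one dummy variable $w$, rescaled coordinates on $B$ as parameters, and $\omega=\varpi$. The field is exact, since $\iota_\xi\vol=\pm d(w\,\iota_\xi d\theta)$. We obtain submersions $u_b\circ\Phi(\cdot,0,b)$ with kernel $\C\varpi(b)$. They are $C^1$-close to $u$, so they embed $\T^{n+1}$. These are the required tori. \qed

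\subsection{Proof of Theorem~\ref{thm:A} (ii)}

We follow the infinitesimal method of Noether--Lefschetz theory. We may assume that $B$ is a ball. Put $c=\nu_n-\dim B$, and suppose that $c<n-1$.

The coordinate $n$-tori give constant homology classes. Let $\alpha_1,\dots,\alpha_{n+1}$ be the primitive parts of their Poincar\'e duals, and let $\varpi\colon B\to\C^{n+1}$ be their periods. By \eqref{eq:const}, $\ell\cdot\varpi$ has no zeros for $\ell\in\Q^{n+1}\setminus\{0\}$. In particular, the $\alpha_j$ are linearly independent. By Hurwitz's theorem, if $\ell$ is real and $\ell\cdot\varpi$ vanishes at one point, then it vanishes identically. Such $\ell$ form a space of dimension $n-1$. The classes $\sum\ell_j\alpha_j$ thus span a flat subspace $\Gamma\subset F^1H^n_{\rm prim}$ of dimension $n-1$.

Take a point $b$ near which all $\Gamma\cap F^j$ have constant rank, and let $R$ be the Jacobian ring of $X_b$. It is Gorenstein with socle degree $nd$. Moreover $\mathrm{Gr}_F^jH^n_{\rm prim}=R_{(n-j)d}$, and $T_bB\subset R_d$ acts by multiplication up to nonzero constants \cite[Chapter 6]{Voi}. Put $\Gamma^j=\mathrm{Gr}^j_F\Gamma$. Then $T_bB\cdot\Gamma^j\subset\Gamma^{j-1}$ and $\Gamma^0=0$, so $\dim\Gamma^1\le c$ by duality. Hence there is a nonzero $\beta\in\Gamma^j$ with $j\ge2$, and
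\[
\dim R_d\beta\le c+n-2<2d.
\]
Replacing $\beta$ by a nonzero multiple in $R_{(n-2)d}$, we obtain a Gorenstein ring $R'=R/\mathrm{Ann}(\beta)$ of socle degree $2d$ with $\dim R'_d<2d$.

Let $l$ be a general linear form and $g(k)=\dim(R'/lR')_k$. We use three special cases of the theorems in \cite{Gre}.
\begin{itemize}
\item (Green) $\dim R'_d\le2d$ implies $g(d)\le1$.
\item (Macaulay) If $k\ge1$ and $g(k)\le1$, then $g(k+1)\le g(k)$.
\item (Gotzmann) If $k\ge1$ and $g(k)=g(k+1)=1$, the relations of degree $k$ have a common zero.
\end{itemize}
The last case cannot occur for $k\ge d-1$, as $X_b$ is smooth. So $g(k)=0$ for $k>d$. By duality, $l\colon R'_{k-1}\to R'_k$ is injective for $k\le d$, and hence $\dim R'_d=\sum_{k\le d}g(k)$.

If $g(d)=1$, then $g(k)\ge2$ for $1\le k<d$. This gives $\dim R'_d\ge2d$, a contradiction.

If $g(d)=0$, the maps $R'_{d-1}\to R'_d\to R'_{d+1}$ given by $l$ are bijective. The operators $l^{-1}x$ on $R'_{d-1}$, where $x$ runs through the linear forms, then commute. Let $\psi$ be a common eigenvector in the dual space. Its eigenvalues define a point $z$ with $l(z)=1$, and $\psi(xh)=x(z)\psi(lh)$ for $\deg h=d-2$. Hence $\psi$ is a nonzero multiple of evaluation at $z$. All partial derivatives of the equation of $X_b$ therefore vanish at $z$, again a contradiction. \qed

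\subsection{Proof of Theorem~\ref{thm:B} (i)}

Take $s$ from Proposition~\ref{prop:twist} (a), and put $\sigma=ns+n$. Let $A$ be given by Proposition~\ref{prop:KAM} for $a=2$ and smoothness $s+1$. Put $N_0=ms(s+1)+1$ and $M=AN_0+1$. Intersect $\mathcal T_{s,M}$ with the dense open set of Lemma~\ref{lem:H}, and let $\mathcal U$ consist of the smooth $F$ in the image of this intersection. It is Zariski open and dense.

Fix $F\in\mathcal U$ and a corresponding $E$. As parameters $p$ we use coordinates on $\cH_M\times\C^*$ centered at $((F,E),1)$, where the last factor multiplies the field $\xi$ of Proposition~\ref{prop:normal}. Then $p\mapsto\omega(0,p)\in\C^n$ is a submersion. We may therefore choose coordinates $p=(p',p'')$, defined on the polydisc of radius $2$, such that
\begin{equation}\label{eq:coords}
\omega(0,p)=\omega(0,0)+\kappa p'\qquad(\kappa>0).
\end{equation}

Let $\delta_r(\theta,w)=(\theta,rw)$ with $r$ small, and put $\gamma=r^{N_0}$. On $\T^2_\rho\times\{|w_i|<3\}$ we have
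\[
\delta_r^*\xi=Z_{\omega(r^mI,p)}+P,\qquad|P|=O(r^M)\le\gamma^A.
\]
This field is exact, because a closed $n$-form on a domain homotopy equivalent to $\T^2$ is exact when $n\ge3$. Proposition~\ref{prop:KAM} gives $\omega_*$, $\Phi$ and $G$.

By the twist condition, the restriction of $\omega_*(\cdot,0)$ to any radial segment of $\{\frac12\le|I|\le1\}$ satisfies the hypothesis of Lemma~\ref{lem:dioph} (a), with $\beta$ a constant multiple of $r^{ms}$. We have $\beta^{-1}(\gamma/\beta)^{1/s}=O(r^{1/s})$. So for small $r$ the set
\[
J=\{I:\tfrac12\le|I|<1,\ \omega_*(I,0)\in\DC(2\gamma,ns)\}
\]
has positive area.

We claim that $\Psi_p=U_p\circ\delta_r\circ\Phi(\cdot,\cdot,p)$ embeds $\T^2\times\{|w_i|<2\}$ as an open set. The restriction of $U_p$ to real $\theta$ is a diffeomorphism onto a neighborhood of the cubic. Composing $U_p$ with its inverse gives a smooth retraction $\mathsf R$ onto $\{\mathrm{Im}\,\theta=0\}$ which preserves $\{w=0\}$. So $\delta_r^{-1}\mathsf R\delta_r$ is bounded in $C^2$ uniformly in $r$. For real $\theta$, its composite with $\Phi$ is thus $O(\gamma)$-close to the identity in $C^1$. This proves the claim.

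By Proposition~\ref{prop:KAM} (i), $\Psi_p$ maps every free $\T^n$-orbit in this set lying over $y\in G$ to a linear $n$-torus of frequency $\omega_*(y)$. The orbits with $p=0$ and $I\in J$ give the required family. \qed

\subsection{Proof of Theorem~\ref{thm:B} (ii)}

The idea is as follows. If many tori lay in divisors, these divisors would deform with $F$ and trap all nearby tori. We then let $I$ tend to $0$ while moving $F$ so that the frequency stays fixed. The limits contradict Proposition~\ref{prop:twist} (b).

For $y=(I,p)\in G$, let $u_y$ be the torus given by the orbit of $\theta=0$, $w=(1,\dots,1,I)$. When $I\neq0$, all our tori over $y$ have the same Zariski closure, namely that of the image of the connected hypersurface $\{w_1\cdots w_m=I\}$. It suffices to show that $u_{(I,0)}$ is Zariski dense for all but countably many $I\in J$. Suppose otherwise.

\emph{Step 1: a moving divisor.} A proper Zariski closure is an integral divisor. A given divisor contains $u_{(I,0)}$ for only finitely many $I\in J$. Indeed, the corresponding hypersurfaces $\Phi(\{w_1\cdots w_m=I\})$ are distinct components of its preimage in the image of $\Phi(\cdot,\cdot,0)$, and they all meet a fixed compact set.

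So for some $y_0=(I_0,0)$ with $I_0\in J$, the Zariski closure $Y$ of $u_{y_0}$ is a divisor not defined over the countable field $\overline{\Q(F)}$. By the Lefschetz theorem, $Y\in|\cO_{X_F}(e)|$ for some $e$.

Let $T$ be the $\overline\Q$-Zariski closure of $t_0=(F,Y)$ in the relative linear system of $\cO(e)$ over $\cP$. The point $t_0$ is generic in $T$, and $F$ is generic in $\cP$. Hence $T$ is smooth at $t_0$, and $T\to\cP$ is a submersion there with fibers of positive dimension. Moreover, the normalization $\tilde{\mathcal Y}\to T$ of the universal divisor is flat near $t_0$, and its fiber there is the normalization $\tilde Y$ of $Y$. Restrict this family to a small embedded ball $T'\ni t_0$ which submerses to $\cP$ with one-dimensional fibers. Let $\pi\colon\tilde{\mathcal Y}\to\mathcal X$ be the map to the universal hypersurface. Source and target now have the same dimension.

\emph{Step 2: nearby tori lie in divisors.} Locally $u_{y_0}$ submerses onto a smooth branch of $Y$. So it lifts to a submersion $\tilde u$ into the smooth locus of $\tilde Y$, along which $\tilde{\mathcal Y}$ is smooth.

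A nonzero tangent vector to the fiber of $T'\to\cP$ is a nonzero section of $\cO_Y(e)$. It defines a normal vector field along $\pi$. Contracting with $\Omega_F$ gives a nonzero holomorphic $(n-1)$-form on $\tilde Y_{\rm reg}$, whose zeros are the critical points of $\pi$. By \eqref{eq:const}, this form has no zeros on the image of $\tilde u$.

Thus $\pi$ is locally biholomorphic along $\tilde u(\T^n)$, and it is injective on this compact set. Its inverse gives a holomorphic map to the ball $T'$ from a neighborhood of $u_{y_0}(\T^n)$ in $\mathcal X$. By Liouville's theorem this map is constant on entire curves. Consequently, for all $y\in G$ near $y_0$,
\begin{equation}\label{eq:alg}
\text{$u_y$ lies in a member of $|\cO(e)|$ on its hypersurface.}
\end{equation}

\emph{Step 3: continuation at fixed frequency.} By \eqref{eq:coords}, $\omega_*$ is $O(r)$-close in $C^1$ to $\omega(0,0)+\kappa p'$. For $\omega'$ near $\omega_*(y_0)$, the contraction principle shows that the level set $\Sigma_{\omega'}=\{\omega_*=\omega'\}$ is a $C^1$ graph $p'=p'(I,p'')$ over the whole open unit polydisc. This graph passes near $y_0$.

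If $\omega'\in\DC(\gamma,\sigma)$, then $\Sigma_{\omega'}\subset G$. By Proposition~\ref{prop:KAM} (i), it is a connected complex manifold on which $u_y$ depends holomorphically on $y$. Condition \eqref{eq:alg} is a rank condition that holds on a nonempty open subset of $\Sigma_{\omega'}$, so it holds on all of $\Sigma_{\omega'}$. By Lemma~\ref{lem:dioph} (b), these $\omega'$ have positive measure. Hence the set of $p$ for which $(0,p)$ lies in $G$ and satisfies \eqref{eq:alg} has positive measure.

\emph{Step 4: the contradiction.} For such $p$, a nonzero section of $\cO(e)$ vanishes on $\Psi_p(\{w_m=0\})$. The smooth hypersurface $\delta_r\Phi(\{w_m=0\})$ is $\xi$-invariant. By Proposition~\ref{prop:KAM} (ii), it contains $\{w=0\}$ and is tangent to $\{w_m=0\}$ along it.

Let $M'\ge M$, and suppose that the pair given by $p$ lies in $\cH_{M'}$. By Lemma~\ref{lem:compare}, in an $M'$-normal presentation our hypersurface is an invariant graph $w_i=h$ with $h=O(|w|^2)$. If the lowest homogeneous part $h_j$ had degree $j\le M'$, invariance would give $Z_{\omega(0)}h_j=\lambda_ih_j$, where $Z_{\omega(0)}w_i=\lambda_iw_i$. As $h_j$ does not involve $w_i$, the definition of $\cH_{M'}$ forces $h_j=0$. So $h=O(|w|^{M'+1})$, and the pair lies in $\mathcal A_{e,M'}$.

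Thus the analytic subset $\mathcal A_{e,M'}$ of the connected manifold $\cH_{M'}$ has positive measure for every $M'\ge M$. This contradicts Proposition~\ref{prop:twist} (b). \qed

\section{Calculation of the twist}\label{sec:calc}

We prove Proposition~\ref{prop:twist} by deforming a singular hypersurface swept out by plane cubics.

Let $f(x),g(x)$ be general cubic forms, and let $\Theta=x_0dx_1\wedge dx_2-x_1dx_0\wedge dx_2+x_2dx_0\wedge dx_1$. For $t$ near $1$, let $a_1(t),a_2(t)$ be an oriented basis of periods of $dz=\mathrm{Res}\,\Theta/(f-tg)$ on $\{f=tg\}$. We may assume that
\begin{equation}\label{eq:wronski}
\bigl(a_1^{(m)}a_2^{(mk)}-a_2^{(m)}a_1^{(mk)}\bigr)(1)\ne0\quad\text{for some }k\ge2.
\end{equation}
Indeed, near a nodal member $t=t_1$ we can choose the basis so that $a_1$ is holomorphic with $a_1(t_1)\neq0$, and $a_2-a_1\log(t-t_1)/(2\pi\ii)$ is holomorphic. Periods are $O(1/t)$ at infinity, so $a_1$ is not a polynomial. For large $k$, the function $a_1^{(m)}a_2^{(mk)}/a_2^{(m)}$ then has a pole at $t_1$ and cannot equal $a_1^{(mk)}$. Rescaling $g$ gives \eqref{eq:wronski}.

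Choose general linear forms $h_1(x),\dots,h_m(x)$, with product $h$. For $b\in\C^m$ near $\mathbf 1$, put $t=b_1\cdots b_m$ and
\[
F_0=fh-g\,v_1\cdots v_m,\qquad E_b=\{f=tg,\ v_i=b_ih_i\ (1\le i\le m)\}\subset X_{F_0}.
\]
On $N_{E_b/\PP^{n+1}}=\cO(3)\oplus\cO(1)^m$ we have
\[
dF_0(y_0,\dots,y_m)=h\Bigl(y_0-tg\sum_i\frac{y_i}{b_ih_i}\Bigr).
\]
At most one of $g,h_1,\dots,h_m$ vanishes at any point of $E_b$. So this map is surjective, and its kernel $N$ is trivialized by the fields $\partial_{b_i}$, given by $y_0=tg/b_i$, $y_i=h_i$. For $F_1\in\cP$, let $\mathrm{ob}(F_1)\in H^1(E_b,N)$ be the image of $F_1|_{E_b}$ under the connecting homomorphism. Then
\[
\eta_{F_1}(b)=\int_{E_b}\mathrm{ob}(F_1)\wedge dz
\]
is a holomorphic vector field in $b$. Let $\mathfrak V$ be the linear space of these fields.

\begin{lemma}\label{lem:fields}
The space $\mathfrak V$ contains $b_j^r\partial_{b_i}$ for $i\ne j$ and $r\in\{-1,0,1\}$.
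\end{lemma}

\begin{proof}
Take $F_1=Q\,h_j^{1-r}v_j^{1+r}\prod_{l\ne i,j}v_l$, where $Q(x)$ is a cubic form. On $E_b$, it lifts to $y_0=b_j^rtQh_j/(b_ih_i)$ away from $\{h_i=0\}$, and to $y_i=-b_j^rQh_j/g$ near $\{h_i=0\}$. The difference of the two lifts is $b_j^r\frac{Qh_j}{gh_i}\partial_{b_i}$. So $\eta_{F_1}=c\,b_j^r\partial_{b_i}$, where $c$ is $\pm2\pi\ii$ times the sum of the residues at $\{f=tg\}$ of the $1$-form
\[
\mathrm{Res}_{h_i=0}\ \frac{Qh_j\,\Theta}{h_i\,g\,(f-tg)}
\]
on the line $\{h_i=0\}$. By the residue theorem we may sum instead over the three zeros of $g$, where $f-tg=f$. Hence $c$ is independent of $t$, and is nonzero for general $Q$.
\end{proof}

Fix $\lambda\in\C^m$ such that $\alpha\cdot\lambda=0$, for $\alpha\in\Z^m$, holds exactly when $\alpha\in\Z\mathbf 1$. Let $\eta\in\mathfrak V$ vanish at $\mathbf 1$ with eigenvalues $\lambda$. Given linear eigencoordinates, the Poincar\'e--Dulac procedure provides formal coordinates $w$ in which
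\[
\eta=\sum_i\lambda_i(I)\,w_i\partial_{w_i}.
\]
We take the transformation without nonlinear resonant terms, so that each finite jet depends holomorphically on the field. For a function $a(b)$, let $\langle a\rangle(I)$ be the part of its expansion in $w$ consisting of powers of $I$.

\begin{lemma}\label{lem:average}
\begin{enumerate}[label=(\alph*)]
\item If $\langle a_1\rangle,\langle a_2\rangle,\lambda_1(I),\dots,\lambda_{m-1}(I)$ are linearly independent modulo $I^{s+1}$, then $\mathcal T_{s,M}\ne\emptyset$ for all $M>ms$.
\item If no nonzero polynomial in $b$ of degree at most $ne$ is $O(|w|^M)$ on one of the $\{w_i=0\}$, then $\mathcal A_{e,M}\ne\cH_M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\eta=\eta_{F_1}$, $F_\ve=F_0+\ve F_1$ and $\zeta=b-\mathbf 1$.

\emph{The cubic.} Restriction of $F_\ve$ defines a section of the bundle with fibers $H^0(E,\cO(d))$ over the manifold of plane cubics. At $\ve=0$ it vanishes on the family $\{E_b\}$. Its derivative there has kernel $H^0(N)$, the tangent space of this family, and cokernel $H^1(N)$. Solve for the components in the image by the implicit function theorem. Up to an invertible matrix, the remaining equation is $\ve(\eta(b)+O(\ve))=0$. Since $\mathbf 1$ is a nondegenerate zero of $\eta$, we obtain a holomorphic family of plane cubics $E^\ve\subset X_{F_\ve}$ with $E^0=E_{\mathbf 1}$.

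\emph{A presentation.} Let $U_0(\theta,\zeta)$ be the point $z=a_1\theta_1+a_2\theta_2$ of $E_b$, measured from a holomorphic section. Extend $U_0$ to maps $U'_\ve$ into $X_{F_\ve}$ by Lemma~\ref{lem:ext}. The linear parametrization of $E^\ve$, of modulus $\tau_\ve$, lifts through the open embedding $(U'_\ve,\theta_2)$ to a map $j_\ve(\theta)$. Then $U_\ve(\theta,\zeta)=U'_\ve(j_\ve(\theta)+(0,\zeta))$ is a presentation.

Let $\xi_\ve$ span its kernel, normalized by $\xi_\ve(\theta_2)=-a_1$, so that $\xi_0=a_2\partial_{\theta_1}-a_1\partial_{\theta_2}$. Denote derivatives at $\ve=0$ by a dot. For real $\theta$, the normal component of $-\dot U$ is a smooth lift of $F_1|_{E_b}$. Differentiating $dU_\ve(\xi_\ve)=0$ shows that the $\zeta$-component of $\dot\xi$ is obtained by applying $\xi_0$ to this lift. Since $\bar\partial\psi\wedge dz=\xi_0(\psi)\,d\theta_1\wedge d\theta_2$ for functions $\psi$ on $E_b$, the mean of that component is $\eta$.

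\emph{Averaging.} On $\{\zeta=0\}$ the field $\xi_\ve$ equals $\mathsf D=a_1(1)(\tau_\ve\partial_{\theta_1}-\partial_{\theta_2})$. On Fourier series with mean zero which converge absolutely on a closed strip, $\mathsf D$ has a bounded inverse. Write the linear part of the $\zeta$-component of $\xi_\ve$ as $\ve\mathsf B(\theta)\zeta$. The equation
\[
\mathsf C=1+\ve\mathsf D^{-1}\bigl(\mathsf B\mathsf C-\mathsf C\cdot\mathrm{mean}(\mathsf B\mathsf C)\bigr)
\]
is solved by contraction, and the substitution $\zeta\mapsto\mathsf C(\theta)\zeta$ makes the linear part independent of $\theta$.

In each order $1,\dots,M-1$, the homological operator is now $\mathsf D$ plus a constant matrix of size $O(\ve)$. So all nonconstant Fourier modes in these orders can be removed. These changes are holomorphic in $\ve$ and trivial at $\ve=0$. They alter the $\zeta$-component of $\dot\xi$ by a $\xi_0$-derivative, which has mean zero. Thus, modulo order $M$,
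\[
\xi_\ve=(a_2+O(\ve))\partial_{\theta_1}-(a_1+O(\ve))\partial_{\theta_2}+\ve(\eta+O(\ve)),
\]
with coefficients independent of $\theta$. Now pass to Poincar\'e--Dulac coordinates $w$ for $\eta+O(\ve)$ up to order $M$. This change is still holomorphic at $\ve=0$.

By \eqref{eq:flat}, the normal bundle of $E^\ve$ is a sum of flat line bundles with
\[
\mu_i=\frac{\ve(\lambda_i+O(\ve))}{2\pi\ii\,a_1(1)}.
\]
Its determinant is trivial and the $\mu_i$ are small, so $\sum\mu_i=0$. For small $\ve\ne0$ it follows that $(F_\ve,E^\ve)\in\cH_M$. Finally, a translation of $\theta$ by $\ve^{-1}$ times a polynomial in $w$ removes the noninvariant monomials of degree less than $M$ from the $\theta$-components. We obtain an $M$-normal presentation with frequency
\[
\Bigl(\langle a_2\rangle+O(\ve),\ -\langle a_1\rangle+O(\ve),\ \frac{\ve}{2\pi\ii}\bigl(\lambda_i(I)+O(\ve)\bigr)_{i<m}\Bigr).
\]
This proves (a).

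For (b), the last translation does not affect vanishing orders on $\{w_i=0\}$, so we may omit it. If $\mathcal A_{e,M}=\cH_M$, letting $\ve\to0$ gives a nonzero $\varsigma\in H^0(X_{F_0},\cO(e))$ that is $O(|w|^M)$ on some $\{w_i=0\}$. Let $c(t)$ be the coefficient of $x_0^3$ in $f-tg$. Division by $f-tg$ gives
\[
c(t)^e\,\varsigma|_{E_b}=\sum_{|\beta|=e,\ \beta_0\le2}\varsigma_\beta(b)\,x^\beta,\qquad\deg\varsigma_\beta\le e+me=ne.
\]
These monomials form a basis of $H^0(E_b,\cO(e))$, so every $\varsigma_\beta$ is $O(|w|^M)$ on $\{w_i=0\}$. They are not all zero, since $X_{F_0}$ is integral and the $E_b$ cover an open subset. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twist}]
The $\lambda_l$ are distinct and nonzero. For $\kappa\in(\C^*)^m$, define affine coordinates $W$ by
\[
1-b_j=\Lambda_j=\sum_l\mathsf A_{jl}W_l,\qquad\mathsf A_{jl}=\kappa_j\lambda_l^{j-1},
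\]
and put $\eta^0=\sum\lambda_lW_l\partial_{W_l}$. For $j<m$, the function $\eta^0\Lambda_j$ is a multiple of $\Lambda_{j+1}$. Since $\sum\lambda_l=0$, the function $\eta^0\Lambda_m$ is a combination of $\Lambda_1,\dots,\Lambda_{m-1}$. So $\eta^0\in\mathfrak V$ by Lemma~\ref{lem:fields}.

If $c\in\C^m$ and $\sum c_l=0$, the constant field $\sum_l(c_l/\mathsf A_{jl})\partial_{W_l}$ annihilates $b_j$. As $\Lambda_j^2/(1-\Lambda_j)=b_j^{-1}-2+b_j$, the same lemma gives
\[
\eta^{j,c}=\frac{\Lambda_j^2}{1-\Lambda_j}\sum_l\frac{c_l}{\mathsf A_{jl}}\partial_{W_l}\in\mathfrak V.
\]
By the multinomial theorem, the resonant part of this field is $\psi(\pi_jI)\sum c_lW_l\partial_{W_l}$, where
\[
I=\prod_lW_l,\qquad\pi_j=\prod_l\mathsf A_{jl},\qquad\psi(I)=\sum_{k\ge1}\frac{(mk+1)!}{(k!)^m(k+1)}I^k.
\]

(a) Let $\langle a\rangle_0$ denote the average for $\eta^0$, that is, in the coordinates $W$. Its coefficients are polynomials in $\kappa$. At $\kappa=(1,0,\dots,0)$ we have $t=1-\sum W_l$, and the coefficient of $I^k$ in $\langle a_i\rangle_0$ is $(-1)^{mk}a_i^{(mk)}(1)/(k!)^m$. By \eqref{eq:wronski}, the series $1,\langle a_1\rangle_0,\langle a_2\rangle_0$ are independent for general $\kappa$.

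For general $\kappa$ the $\pi_j$ are also distinct and nonzero, so $1,\psi(\pi_1I),\dots,\psi(\pi_mI)$ are independent by Vandermonde's determinant. Hence there is a set $\mathcal J$ of $m-2$ indices such that the $n$ series
\[
1,\quad\langle a_1\rangle_0,\quad\langle a_2\rangle_0,\quad\psi(\pi_jI)\ \ (j\in\mathcal J)
\]
are independent. They remain so modulo $I^{s+1}$ for some $s$.

Complete $\lambda$ by vectors $c^j$, $j\in\mathcal J$, to a basis of $\{\sum c_l=0\}$. Take $\eta=\eta^0+\delta\sum_{j\in\mathcal J}\eta^{j,c^j}$. Coefficientwise,
\[
\lambda(I)=\lambda+\delta\sum_{j\in\mathcal J}\psi(\pi_jI)\,c^j+O(\delta^2),\qquad\langle a_i\rangle=\langle a_i\rangle_0+O(\delta).
\]
So $\lambda_1(I),\dots,\lambda_{m-1}(I)$ have the same span as certain series $1+O(\delta^2)$ and $\psi(\pi_jI)+O(\delta)$, $j\in\mathcal J$. Lemma~\ref{lem:average} (a) applies for small $\delta\ne0$.

(b) Take $\kappa=\mathbf 1$ and $\eta=\eta^0+\delta\eta^{1,\lambda}$. The formal hypersurface $\{w_i=0\}$ is a graph $W_i=\delta(g_i+O(\delta))$ over the other variables, where
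\[
(\eta^0-\lambda_i)g_i=\lambda_i\frac{\Lambda_1^2}{1-\Lambda_1}\Big|_{W_i=0}.
\]
On the $W_l$-axis, $l\ne i$, this gives $g_i=\lambda_i\sum_{k\ge2}W_l^k/(k\lambda_l-\lambda_i)$. This series differs from $-(\lambda_i/\lambda_l)\log(1-W_l)$ by a function bounded on the unit disc, so it is not algebraic. Restrictions of algebraic power series to coordinate axes are algebraic. Hence no $g_i$ is algebraic.

The polynomials of degree at most $ne$ form a finite-dimensional space. So for every large $M$, no nonzero such polynomial vanishes to order $M$ on one of the graphs $W_i=g_i$. For this $M$ and small $\delta\ne0$, the same is true of the graphs $W_i=g_i+O(\delta)$. Rescaling $W_i$ by $\delta$ shows that it is true of the $\{w_i=0\}$. Lemma~\ref{lem:average} (b) completes the proof.
\end{proof}

\end{document}
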